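\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\UU}{\mathcal U}
\newcommand{\V}{\mathbf V}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Higher Chow cycles on CM Abelian surfaces and the global form of the non-Archimedean Hodge-$\D$-conjecture}
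\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an Abelian surface with complex multiplication, or a $K3$ surface with complex multiplication and Picard number at least $16$, defined over $\Q$ or given by a suitable model over a ring class field. We prove that the boundary map from $CH^2(X,1)$ to the direct sum, over \emph{all} primes of good reduction, of the Picard groups of the special fibres has torsion cokernel. It follows that $CH^2(X)$ has finite $n$-torsion for every $n$ and, for Abelian surfaces, that a Bloch--Kato Selmer group vanishes. The higher Chow cycles come from translations of elliptic $K3$ surfaces.
\end{abstract}

\section{Introduction}

This paper proves the global form of the non-Archimedean Hodge-$\D$-conjecture for Abelian surfaces with complex multiplication over $\Q$, and for suitable models of all such surfaces over ring class fields. The local form, which Sreekantan \cite{Sr} studied for Abelian surfaces, asks for a higher Chow cycle with prescribed boundary at one prime. The global form, which he singles out as much harder, prescribes the boundary at all primes together. It is predicted by the conjectures of Beilinson and Tate, and it is the analogue in codimension two of the fact that class groups are torsion.

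\begin{conj}\label{conj}
Let $X$ be a smooth projective variety over a number field $K$, and let $\XX$ be a smooth proper model over a non-empty open set $U\subset\operatorname{Spec}\OO_K$. Then
$$CH^2(X,1)\otimes\Q\stackrel{\partial}{\longrightarrow}\bigoplus_{u\in U}\Pic(\XX_u)\otimes\Q$$
is surjective. Equivalently, $\Sigma_X=\Ker\{CH^2(\XX)\to CH^2(X)\}$ is torsion.
\end{conj}

The earlier results are as follows.
\begin{itemize}
\item If $H^2(X,\OO_X)=0$, decomposable cycles suffice; see \cite{CTR}.
\item Mildenhall \cite{Mi} and Flach \cite{Fl} treated the square of an elliptic curve over $\Q$, using modular units. Langer and Saito \cite{LS} applied this to torsion zero-cycles.
\item Langer \cite{La1} and Otsubo \cite{Ot} treated two $K3$ surfaces of Picard number $20$, the elliptic modular surface of level $4$ and the Fermat quartic.
\item There are partial results for Hilbert modular surfaces \cite{La2} and squares of modular curves \cite{Kim}.
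\item For a single prime, with no control at the others, there are the theorems of Spiess \cite{Sp} on products of elliptic curves and of Sreekantan \cite{Sr} on Abelian surfaces. The Archimedean counterpart is due to Chen and Lewis \cite{CL}.
\end{itemize}
To our knowledge the conjecture was open for every geometrically simple Abelian surface, and for every product of two geometrically non-isogenous elliptic curves. We prove the following.

\begin{thm}\label{main}
Let $X$ be an Abelian surface with complex multiplication over $\Qb$, or a $K3$ surface with complex multiplication and geometric Picard number at least $16$. Suppose that $X$ is defined over $K=\Q$ or, more generally, that it is anticyclotomic over a number field $K$ (Definition \ref{ac}). Then:
\begin{itemize}
\item Conjecture \ref{conj} holds for $X$.
\item The $n$-torsion subgroup of $CH^2(X)$ is finite for every $n\geq1$.
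\item If $X$ is Abelian, $H^1_f(K,H^2(X_{\Qb},\Q_\ell(1)))=0$ for every prime $\ell$.
\end{itemize}
\end{thm}

Every such surface over $\Qb$ has an anticyclotomic model. No prime is excluded, and Theorem \ref{ladic} also controls the boundary at the primes of bad reduction. The primes at which the Picard number of $X$ jumps are the supersingular ones, which were left out in \cite{Sr}. We do not prove that $\Sigma_X$ is finite, and we do not treat surfaces without complex multiplication.

The paper is arranged as follows. Section 3 describes the new cycles in the special fibres. Each has a norm $\alpha$ in a totally real field $F$, and $\alpha$ determines the prime of $F$ over which the cycle lives. This is how we separate the primes. In Sections 4 and 5 we construct higher Chow cycles on families of $K3$ surfaces, and show that their boundaries force a certain generating series to be modular.

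If the conjecture failed, some non-zero linear form would kill all boundaries. Its values on the new cycles, indexed by $\alpha$, make up a formal Hilbert series with modular restriction to the diagonal. Section 6 shows that such a series is a Hilbert cusp form. In Section 7 we compare this form with theta series and find that it has coefficients which grow too fast. Section 8 contains the applications.

Several of these ideas have precedents. A link between weakly holomorphic forms and higher Chow cycles was proposed by Sreekantan \cite{Sr2}, following Mellit \cite{Me}; see Du \cite{Du} for Heegner cycles on Kuga--Sato varieties. The passage from relations to modularity is Borcherds' method \cite{Bo}. Intersection numbers at CM points are organized into Hilbert series in \cite{GZ,BKY,AGHM}. Convergence theorems for formal modular forms are due to Bruinier and Raum \cite{BR} and to Pollack \cite{Po}, from whom we take the use of a quantitative Sturm bound. The relation in Proposition \ref{cubic} was suggested by the anomaly equations for elliptic threefolds \cite{Pa}.

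\section{Notation}
\begin{itemize}
\item $\Qb\subset\C$ contains all number fields, and $G_K=\operatorname{Gal}(\Qb/K)$.
\item $u$ is a finite place of $K$, with decomposition group $G_u$.
\item $v$ is a finite place of $\Qb$, lying over $p$, with $\ord_v(p)=1$.
\item $H_\ell=H^2(X_{\Qb},\Q_\ell(1))$.
\item $Q$ is a quadratic form and $[x,y]=Q(x+y)-Q(x)-Q(y)$. On the cohomology of a surface, $[x,y]=-(x\cdot y)$. A \emph{root} is a lattice vector with $Q=1$.
\item $\V$ is the rational space of the even unimodular lattice of signature $(10,2)$.
\item $\hat L=L\otimes\hat\Z$ for a lattice $L$. Subscripts select places and superscripts omit them.
\item $\Sc(\,\cdot\,)$ is the space of locally constant, compactly supported complex functions.
\item $e(z)=e^{2\pi iz}$ and $q=e(\tau)$. We also view $e$ as a character of $\A_f/\hat\Z=\Q/\Z$.
\item $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $m(a)=\left(\begin{smallmatrix}a&0\\0&1/a\end{smallmatrix}\right)$ and $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
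\item $\varphi\mapsto\varphi|\gamma$ is the Weil representation, written as a right action and normalized so that forming theta series commutes with the slash operators. In dimension $2k$ one has $(\varphi|n(b))(x)=e(bQ(x))\varphi(x)$ and $(\varphi|m(a))(x)=a^k\varphi(x/a)$ for $a\in\Q_{>0}$.
\end{itemize}

\section{Surfaces with complex multiplication}

\subsection{Anticyclotomic models}

Let $X$ be an Abelian or $K3$ surface over $K$, and let $V\subset H^2(X(\C),\Q(1))$ be the orthogonal complement of the N\'eron--Severi group. We say that $X$ has \emph{complex multiplication} if the Hodge endomorphisms of $V$ form a CM field $E$ with $\dim_EV=1$. For an Abelian surface this is the usual notion over $\Qb$, and $E$ is the reflex field.

The action on the holomorphic $2$-form embeds $E$ in $\Qb$. Let $F$ be its real subfield and $d=[F:\Q]$. \emph{We assume throughout that $d\leq3$}, as is the case in Theorem \ref{main}. There is a unique form $Q_F:V\to F$ with $Q_F(ax)=a\bar aQ_F(x)$ and $Q=\tr Q_F$. It is negative at exactly one real place of $F$.

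Let $E^1$ be the torus of elements of norm one from $E$ to $F$. The group $E^1(\Q)$ is discrete in $E^1(\A_f)$. Class field theory and the map $a\mapsto a/\bar a$ give a surjection
$$r:G_E\longrightarrow E^1(\A_f)/E^1(\Q).$$
In $G_E^{\rm ab}$ its kernel is the image of the transfer from $G_F$, which is generated by the squares $g^2$ with $g\in G_F\setminus G_E$. The fixed field $E^{\rm ac}$ of $\Ker r$ is the union of the ring class fields of $E$. By the main theorem of complex multiplication (for $K3$ surfaces, \cite{Ri}), $G_{KE}$ acts on $V(\A_f)$ through a character $\rho:G_{KE}\to E^1(\A_f)$ lifting $r$. This fixes the normalization of the Artin map.

\begin{defn}\label{ac}
$X$ is \emph{anticyclotomic} over $K$ if $K\subset E^{\rm ac}$ and $\rho$ is trivial on $\Ker r$.
\end{defn}

\begin{lem}
If $K=\Q$, then $X$ is anticyclotomic. In general, $X_{\Qb}$ has an anticyclotomic model.
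\end{lem}

\begin{proof}
Let $K=\Q$. The elements of $E$ are absolute Hodge classes, so $G_\Q$ normalizes $E$. The action on $H^0(\Omega^2)$ shows that it acts on $E$ as on a subfield of $\Qb$. Thus $g\in G_F\setminus G_E$ acts on $V(\A_f)\simeq\A_{E,f}$ by a conjugate-linear isometry $x\mapsto a\bar x$. Then $a\bar a=1$, so $\rho(g^2)=1$.

For the second assertion, let $\sigma\in\Ker r$. For a $K3$ surface, the main theorem and the Torelli theorem give a unique isomorphism $X_{\Qb}\to{}^\sigma X_{\Qb}$ which agrees with $\sigma$ on $H^2(\hat\Z(1))$. For an Abelian surface, the Mumford--Tate group is an extension of $E^1$ by the scalars. The main theorem then gives a unique isomorphism which agrees with $\sigma$ on torsion points up to a scalar in $\hat\Z^*$ congruent to $1$ modulo $3$. In both cases these isomorphisms descend the surface to $E^{\rm ac}$, hence to a number field inside it, with $\Ker r$ acting trivially on $V(\A_f)$.
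\end{proof}

\subsection{New cycles in the special fibres}

An even lattice of signature $(2d-2,2)$ embeds primitively in the even unimodular lattice of signature $(10,2)$, because its rank is at most $6$ \cite[Theorem 1.12.4]{Nik}. So we may fix a decomposition $\V=V\oplus W$ with $W$ positive definite, of Hodge type $(0,0)$.

For an even unimodular lattice $L\subset\V$, let $A$ be the Kuga--Satake variety whose first homology is the Clifford algebra of $L$. It has complex multiplication, so it is defined over $\Qb$ and has good reduction everywhere. Its isogeny class does not depend on $L$.

We use the theory of special endomorphisms \cite[\S4]{AGHM}. The special quasi-endomorphisms of the reduction of $A$ at $v$ form a positive definite rational quadratic space $N_v\oplus W$, embedded isometrically in $\V(\A_f^p)$. The space $N_v$ will play the role of the new part of the N\'eron--Severi group at $v$.

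Let $E$ act on $\V$ by zero on $W$. An element $a$ with $\bar a=-a$ is skew-symmetric. It therefore acts as the commutator with an element of the Clifford algebra, and that element is a quasi-endomorphism of $A$. Such $a$ generate $E$, so $N_v$ is an $E$-vector space.

Let $\p$ be the place of $F$ below $v$, and write $V(\A_f)=V_\p\oplus V^\p$.

\begin{lem}\label{nearby}
\begin{itemize}
\item[(a)] If $\p$ splits in $E$ and $\ell\ne p$, no open subgroup of the decomposition group at $v$ fixes a non-zero vector of $V_\ell$. In particular $N_v=0$.
\item[(b)] Otherwise $N_v$ is a totally positive Hermitian $E$-line. There is a natural map $x\mapsto x^\p$ from $N_v$ to $V^\p$ which is an isometry at each finite place other than $\p$. If $x\neq0$, then $\p$ is the only finite place at which $V$ does not represent $Q_F(x)$.
\item[(c)] If $\sigma\in G_E$ and $s$ lifts $r(\sigma)$, then $N_{\sigma v}=sN_v$ inside $V^\p$.
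\end{itemize}
\end{lem}

\begin{proof}
In case (a), since $\rho$ lifts $r$ and has compact image, any positive power of Frobenius in $G_{KE}$ acts on $V_\ell$ by an element of $E$ which is not a unit above $\p$.

In case (b), $\dim_EN_v=1$ by the Tate conjecture for special endomorphisms; see \cite[\S5.4]{AGHM} and \cite{MP1,KMP}. Write $V_p=V_\p\oplus V_p^\p$. The second summand has Hodge--Tate weights zero. So an open subgroup of inertia acts trivially on it, and it is the space of Frobenius invariants in its own isocrystal. The crystalline realization therefore identifies it with the corresponding summand of $N_v\otimes\Q_p$. The Hermitian lines $N_v$ and $V$ differ at exactly one real place, so by the product formula they differ at $\p$. (Compare \cite[\S7.1]{AGHM}.)

Part (c) is the main theorem of complex multiplication for $A$, together with functoriality of the crystalline comparison.
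\end{proof}

Suppose $N_v\neq0$. Let $\OO$ be the completed strict localization at $v$ of the integers of a large number field. For $x\in(N_v\oplus W)\otimes\Q_p$, put
$$\nu_v(x)=\sup\{\ord_v(a):\ x\text{ lifts to an endomorphism of }A[p^\infty]\text{ over }\OO/a\}.$$
We set $\nu_v(x)=0$ if $x$ is not an endomorphism of the special fibre. This function depends on $L$.

\begin{lem}\label{mult}
\begin{itemize}
\item[(a)] $\nu_v$ is a continuous function to $[0,\infty]$, locally constant where finite, and $\{\nu_v>0\}$ is a lattice on which $[\ ,\ ]$ is integral.
\item[(b)] $\nu_v(x)=\infty$ if and only if the $\p$-component of $x$ is zero and $x$, viewed in $V_p^\p\oplus W_p$, lies in $L_p$.
\item[(c)] There is an integer $M>0$, independent of $v$, such that $M\OO_E$ preserves $L$ and $\nu_v(ax)\ge\nu_v(x)$ for $a\in M\OO_E\otimes\Z_p$.
\end{itemize}
\end{lem}

\begin{proof}
By rigidity of quasi-isogenies, the sets $\{\nu_v\ge n\}$ with $0<n<\infty$ are lattices. This gives (a), since $[x,y]=xy+yx$. By Tate's full faithfulness theorem, $\nu_v(x)=\infty$ exactly when $x$ comes from an element of $L_p$ fixed by inertia. The line $V_\p$ over the field $E_\p$ has non-zero Hodge--Tate weights, so it has no invariants. This gives (b). Finally, commutators with integral elements of the Clifford algebra that are endomorphisms of $A$ preserve $L$ and do not decrease $\nu_v$. The ring without unit generated by those commutators which lie in $E$ contains some $M\OO_E$.
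\end{proof}

The next lemma is the one place in the proof of Conjecture \ref{conj} where Definition \ref{ac} is used.

\begin{lem}\label{separate}
Suppose $X$ is anticyclotomic and $K\supset E$. Let $0\ne x_0\in N_{v_0}$, with $v_0$ over $\p$. Then $x_0^\p$ has a neighbourhood $\Omega\subset V^\p$ with the following property. If $x\in N_v$, $Q_F(x)=Q_F(x_0)$ and $x^\p\in\Omega$, then $v=\sigma v_0$ and $x^\p=\rho(\sigma)x_0^\p$ for some $\sigma\in G_K$.
\end{lem}

\begin{proof}
By Lemma \ref{nearby}(b), $v$ lies over $\p$. As $\p$ does not split, $v=\sigma v_0$ with $\sigma\in G_E$. By Lemma \ref{nearby}(c) and the equality of norms, $x^\p=sx_0^\p$ for some lift $s$ of $r(\sigma)$. The decomposition group of $v_0$ maps onto the image of $E^1_\p$, so after changing $\sigma$ we may assume $s_\p=1$.

The compact group $\rho(G_K)$ has open image modulo the discrete group $E^1(\Q)$, so it is open. If $\Omega$ is small, it follows that $s=\rho(\sigma')$ with $\sigma'\in G_K$. Then $\sigma\in\sigma'\Ker r$, whence $\sigma\in G_K$ and $\rho(\sigma)=s$.
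\end{proof}

\section{Elements of the higher Chow group}

\subsection{The boundary map}\label{boundary}

A \emph{chain} on a surface is a finite sum $\Xi=\sum(C_i,f_i)$ of curves with rational functions. Chains with $\dv\Xi=\sum\dv f_i=0$ represent the elements of $CH^2(\,\cdot\,,1)$. On a model $\XX$ over a discrete valuation ring or a disc, let $\dv_\XX\Xi$ be the sum of the divisors of the $f_i$ on the closures of the $C_i$. If $\dv\Xi=0$, this cycle is vertical and is the boundary $\partial\Xi$.

Let $\pi:\mathsf X\to Y$ be a smooth family of $K3$ surfaces over a smooth base. An element $\xi$ of $CH^2(\,\cdot\,,1)$ of the generic fibre has a class in $H^1(Y^\circ,R^2\pi_*\Q_\ell(2))$ for some dense open $Y^\circ$, and likewise in Betti cohomology. The residue of this class along a divisor is the class of the boundary of $\xi$ there.

We can specialize $\xi$ to any point of $Y$ by applying $\xi\mapsto\partial(\{t\}\cdot\xi)$ for each member $t$ of a regular system of parameters. Cycle classes respect products and residues. So if a direct summand of the class of $\xi$ is unramified near the point, the same summand of the specialized class is its restriction.

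Now let $X$ be as in Section 3. An open subgroup $I$ of the inertia group at $v\nmid\ell$ acts trivially on $H_\ell$, and $\ord_v$ identifies $H^1(I,H_\ell(1))$ with $H_\ell$. This defines Galois equivariant maps
$$\partial_v:CH^2(X_{\Qb},1)\longrightarrow H_\ell$$
at \emph{all} $v\nmid\ell$. At a place of good reduction, $\partial_v$ is the class of the usual boundary divided by a ramification index.

\begin{rem}\label{dec}
Let $D\in NS(X_{\Qb})$ be fixed by $G_u$. Take a large Galois extension $K'/K$, a prime $u'$ of $K'$ fixed by $G_u$, and a generator $a$ of a power of $u'$. The norm of $(D,a)$ has boundary a non-zero multiple of $D$ at $u$, and zero elsewhere. So only the $V$-component of the boundary is at issue.
\end{rem}

\subsection{Cycles over Shimura varieties}

The following definitions apply to $\V$ and to the larger space $\V'$ used below. Let $\D$ be a component of the period domain, and let $\D_x\subset\D$ be the divisor orthogonal to $x$. For a small congruence group $\Gamma$, the variety $Y=\Gamma\backslash\D$ is defined over $\Qb$, and $\V$ gives a local system on it.

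A \emph{special function} $\phi$ is a function on the union of the quadrics $Q=m$ in $\V(\A_f)$, for $m\in\Q_{>0}$, which is the restriction of a Schwartz function on each quadric and is zero on all but finitely many. It defines a divisor with coefficients in the local system,
$$Z(\phi)=\sum_{x\in\V}\phi(x)\,x\cdot\D_x .$$

Choose an isometric embedding of $\V$ in the rational $K3$ lattice. Choose a lattice vector $h\in\V^\perp$ with $h\cdot h>0$ which is orthogonal to no root of $\V^\perp$. For small $\Gamma$ these data give a smooth projective family $\mathsf X$ of $K3$ surfaces. Its base is the open subset of $Y$ where no root orthogonal to $h$ is a Hodge class, and it is defined over $\Qb$ \cite{Ri}.

\begin{defn}
$\phi$ is \emph{principal} if, for some $\Gamma$, there is $\xi\in CH^2(\mathsf X_{\Qb(Y)},1)\otimes\C$ such that the $\V$-component of its class has residue divisor $Z(\phi)$ on $Y$.
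\end{defn}

Fix a similitude $\theta$ of $\V$ with multiplier $2$ which preserves $\D$. For example, use $(a,b)\mapsto(2a,b)$ on two hyperbolic planes and multiplication by $1+i$ on $E_8$.

\begin{lem}\label{functorial}
\begin{itemize}
\item[(a)] Whether $\phi$ is principal does not depend on the family $\mathsf X$.
\item[(b)] If $\phi$ is principal on $\V$, so is $\phi\circ\theta^{-1}$.
\item[(c)] Let $\V'=\V\oplus B'$ with $B'$ positive definite. Suppose some family for $\V'$ is defined at the general point of $\D$. If $\phi'$ is principal on $\V'$, then $\phi(x)=\sum_{w\in B'}\phi'(x+w)$ is principal on $\V$.
\end{itemize}
\end{lem}

\begin{proof}
Every rational Hodge isometry between projective $K3$ surfaces is algebraic \cite{Bus,Huy}. So the identity of $\V$ is induced by a correspondence between the generic fibres of any two families, over a finite extension of $\Qb(Y)$. Applying it and taking the norm proves (a).

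For (b) it is enough, in the same way, to show that $\theta$ is algebraic. Let $\mathsf H$ be the hyperbolic plane. Embed $\V\simeq(\mathsf H^2\oplus E_8(2))\otimes\Q$ in $(\mathsf H^3\oplus E_8^2)\otimes\Q$, using the diagonal of $E_8^2$. The antidiagonal contains no roots. By the Torelli theorem, the exchange of the two factors $E_8$ is therefore induced by a symplectic involution of the general member. The resolved quotient is a $K3$ surface, and pull-back is an algebraic similitude of transcendental parts with multiplier $2$. It differs from $\theta$ by a Hodge isometry, which is algebraic.

For (c), let $\xi'$ be a cycle for $\phi'$. On a small ball around a point $z_0\in\D$ in the larger domain, its class is determined by its residues. So it is the class of
$$\sum_{x'\perp z_0}\phi'(x')\,x'\otimes d\log[x',z].$$
The terms with $x'\in B'$ have no $\V$-component, and the others restrict to $\D$. Hence the specialization of $\xi'$ to the generic point of $Y$ has residue divisor $Z(\phi)$.
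\end{proof}

\section{An element in the higher Chow group of an elliptic $K3$ surface}

Let $B=E_8\otimes\Q$.

\begin{prop}\label{cubic}
Let $L'$ be an even unimodular lattice in $\V\oplus B$, and let $P$ be a harmonic cubic form on $B$. Then the special function
$$\phi_{L',P}(x)=\sum_{\substack{w\in B,\ x+w\in\hat L'\\Q(x)+Q(w)=1}}P(w)$$
is principal.
\end{prop}

The proof takes up the next two subsections.

\subsection{The higher Chow cycle}

Let $s,t_1,t_2\in B\cap L'$ be non-zero and mutually orthogonal. Assume that their span $B_3$ contains no root of $B\cap L'$ and is orthogonal to none. Up to scaling, such triples are Zariski dense among orthogonal triples. The harmonic cubics form an irreducible representation of $SO(B)$, so we may assume
$$P(w)=(w\cdot s)(w\cdot t_1)(w\cdot t_2).$$

Let $\V'=B_3^\perp\subset\V\oplus B$, and take $\mathsf H\oplus L'$ as the $K3$ lattice. A general polarization in $\mathsf H\oplus B_3$ gives a family for $\V'$ which is defined at the general point of $\D$. By Lemma \ref{functorial}, it suffices to find a cycle on any family for $\V'$ with residue divisor
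\begin{equation}\label{target}
\tfrac12\sum_{\beta}(\beta\cdot s)(\beta\cdot t_1)(\beta\cdot t_2)\,\beta'\cdot\D_{\beta'} .
\end{equation}
Here $\beta$ runs through the roots of $L'$, and a prime denotes the $\V'$-component.

Let $f,f^*$ be an isotropic basis of $\mathsf H$ with $f\cdot f^*=1$, and use the polarization $h=f^*+2f$. Consider a root $\delta=af^*+bf+\beta$ with $\beta\in L'$, which is a Hodge class at some point. Then $\beta\cdot\beta\le0$, so $ab\ge-1$. Hence
\begin{equation}\label{nef}
\delta\cdot f>0\quad\Longrightarrow\quad\delta\cdot h=2a+b>0 .
\end{equation}
So the generic fibre $\mathsf X$ is elliptic with fibre class $f$. Its fibres are irreducible, because $B_3$ contains no roots. Translation by the section corresponding to $s$ is an automorphism $g$, which acts on cohomology by
$$g(a)=a+(a\cdot f)s-(a\cdot s)f-\tfrac12(s\cdot s)(a\cdot f)f .$$
It fixes $f$, $t_1$, $t_2$ and $\V'$.

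Choose divisors $D_i$ of class $t_i$ such that $D_2$ has no component in common with $D_1$ or $gD_1$. By Beauville and Voisin \cite{BV}, an intersection of divisors of degree zero on a $K3$ surface is rationally trivial over the algebraic closure. After replacing the $t_i$ by multiples, we thus have a chain $\Xi$ and functions $u_i$, defined over the function field of the base, with
$$\dv\Xi=D_1\cdot D_2,\qquad gD_i=D_i+\dv u_i .$$
Our element of $CH^2(\mathsf X,1)$ is
$$\xi=g\Xi-\Xi-(D_2,u_1)-(gD_1,u_2).$$

\subsection{The boundary}

Take a small disc transversal to a given divisor of the base at a very general point $z_0$. Let $\XX$ be a smooth analytic model of $\mathsf X$ over the disc, bimeromorphic to a projective one. Write $I_\XX(D_1,D_2,\Xi)$ for the $\V'$-component of the class of the vertical cycle
$$\dv_\XX\Xi-\overline D_1\cdot\overline D_2 .$$
The divisor $\dv_\XX u_i$ differs from $\overline{gD_i}-\overline D_i$ by a multiple of the central fibre, and the $t_i$ have no $\V'$-component. So the residue we want is
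\begin{equation}\label{residue}
I_\XX(gD_1,gD_2,g\Xi)-I_\XX(D_1,D_2,\Xi).
\end{equation}

\begin{lem}\label{flop}
Let $\XX^+$ be the flop of $\XX$ in a smooth rational curve $C$ of the central fibre, with class $\delta$ and normal bundle $\OO(-1)^2$. Then
$$I_{\XX^+}(D_1,D_2,\Xi)=I_\XX(D_1,D_2,\Xi)+(\delta\cdot t_1)(\delta\cdot t_2)\,\delta'.$$
\end{lem}

\begin{proof}
Let $\pi:\mathcal Z\to\XX$ and $\pi^+:\mathcal Z\to\XX^+$ be the common blow-up, with exceptional divisor $G=C\times C^+$. Identify the second homology of both models with that of a nearby fibre. Then $C^+$ has class $-\delta$.

Consider the vertical class $\zeta=\dv_{\mathcal Z}\Xi-\pi^*\overline D_1\cdot\pi^*\overline D_2$. As $G$ is compact and is contracted to a curve, $\zeta\cdot G=0$. The classes in $H_2(\mathcal Z,\Q)$ orthogonal to $G$ are those of a nearby fibre, so $\pi_*\zeta=\pi^+_*\zeta$. The $\V'$-component of $\pi_*\zeta$ is $I_\XX$. On the other side,
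$$\pi^*\overline D_i=\pi^{+*}\overline D_i^{\,+}-(\delta\cdot t_i)G,\qquad\pi^+_*(G^2)=-C^+ .$$
So the $\V'$-component of $\pi^+_*\zeta$ is $I_{\XX^+}-(\delta\cdot t_1)(\delta\cdot t_2)\delta'$.
\end{proof}

Let $\omega=h+\epsilon$, where $\epsilon\in L'\otimes\R$ is small, general and of type $(1,1)$ at $z_0$. Take for $\XX$ the model on whose central fibre $\omega$ is K\"ahler. It is a simultaneous resolution of the $h$-polarized family.

Follow the segment from $\omega$ to $g\omega$. By \eqref{nef}, applied to $\delta$ and to $g^{-1}\delta$, it crosses only walls of roots orthogonal to $f$. These are the $\delta=\beta+nf$, with $\beta$ a root of $L'$ orthogonal to $z_0$. For them
$$\delta\cdot\omega=n+\beta\cdot\epsilon,\qquad\delta\cdot g\omega=n+\beta\cdot\epsilon+\beta\cdot s .$$
So for each $\beta$ with $\beta\cdot s<0$, exactly $|\beta\cdot s|$ of these roots pass from positive to negative. The walls are met one at a time.

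When a wall is reached, $\delta$ is the class of a smooth rational curve. Its period vanishes to first order on the disc, because $\beta'\ne0$ and the disc is transversal to $\D_{\beta'}$. So the normal bundle is $\OO(-1)^2$, and the flop gives the model for the next chamber \cite[\S7]{BuRa}.

Let $\XX^*$ be the last model. By the Torelli theorem, $g$ extends to an isomorphism $\XX\to\XX^*$. Since $g$ fixes $\V'$,
$$I_{\XX^*}(gD_1,gD_2,g\Xi)=I_\XX(D_1,D_2,\Xi).$$
By Lemma \ref{flop}, the residue \eqref{residue} is therefore
$$-\sum_{\beta\cdot s<0}|\beta\cdot s|(\beta\cdot t_1)(\beta\cdot t_2)\beta',$$
summed over the roots of $L'$ orthogonal to $z_0$. This agrees with \eqref{target}, and Proposition \ref{cubic} is proved. \qed

\subsection{Relations between special cycles}

\begin{prop}\label{modular}
Let $\Lambda$ be a linear form on the special functions of $\V$ which kills the principal ones. Then for $\varphi\in\Sc(\V(\A_f))$ the series
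$$f_\Lambda(\varphi)=\sum_{m>0}\Lambda(\varphi\cdot1_{Q=m})\,q^m$$
is a cusp form of weight $7$, and $f_\Lambda(\varphi)|\gamma=f_\Lambda(\varphi|\gamma)$ for $\gamma\in SL_2(\Z)$.
\end{prop}

\begin{proof}
Let $S_7$ be the space of cusp forms of weight $7$ on all congruence subgroups. We use two known facts.
\begin{itemize}
\item $S_7$ is spanned by theta series of $B$ with harmonic cubic coefficients. Indeed, the main theorem of \cite{Mu} gives this for forms with values in the Weil representation of $\mathsf H(N)$. That representation is the permutation representation on $(\Z/N)^2$, so all forms on $\Gamma_1(N)$ are obtained. Their $SL_2(\Q)$-translates span $S_7$.
\item The $SL_2(\Z)$-invariants in $\Sc((\V\oplus B)(\A_f))$ are spanned by the functions $1_{\hat L'}$ with $L'$ even unimodular. This is a theorem of Nebe--Rains--Sloane and Skoruppa; see \cite[Theorem 3.1]{Bie}.
\end{itemize}
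Hence the invariant tensors $\sum\varphi_i\otimes G_i$ in $\Sc(\V(\A_f))\otimes S_7$ are spanned by those coming from pairs $(L',P)$. For such a tensor, the coefficient of $q$ in $\sum f_\Lambda(\varphi_i)G_i$ is $\Lambda(\phi_{L',P})$, which is zero by Proposition \ref{cubic}.

Let $\Delta$ be the discriminant form of weight $12$. We have shown that the principal part of $f_\Lambda/\Delta$ pairs to zero with all vector-valued cusp forms of weight $7$. By Serre duality \cite[Theorem 3.1]{Bo}, it is the principal part of a weakly holomorphic form of weight $-5$, which is unique. So there is a unique $SL_2(\Z)$-equivariant map $h_\Lambda:\Sc(\V(\A_f))\to S_7$ with
$$f_\Lambda(\varphi)=h_\Lambda(\varphi)+O(q).$$

It remains to improve the error term. By Lemma \ref{functorial}(b), $\Lambda'(\phi)=\Lambda(\phi\circ\theta^{-1})$ also kills the principal functions. Put
$$h'(\varphi)(\tau)=h_{\Lambda'}(\varphi\circ\theta)(2\tau).$$
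Then $f_\Lambda(\varphi)=h'(\varphi)+O(q^2)$. Doubling the quadratic form conjugates the Weil representation by $\operatorname{diag}(2,1)$. So $h'$ is equivariant for the conjugate of $SL_2(\Z)$ which contains $\Gamma_0(2)$ and $J'=Jm(2)$.

Since $Z(\phi(\cdot/a))=aZ(\phi)$, we have $f_\Lambda(\varphi|m(a))=f_\Lambda(\varphi)|m(a)$ as formal series. Therefore
$$h'(\varphi)|J=h'(\varphi|J')|m(1/2)=f_\Lambda(\varphi|J)+O(q^{1/2})=h_\Lambda(\varphi)|J+O(q^{1/2}).$$
Thus $h_\Lambda-h'$ is $\Gamma_0(2)$-equivariant. At both cusps it vanishes at least to the order of $\eta(\tau)^8\eta(2\tau)^8$, where $\eta$ is Dedekind's function. The quotient is holomorphic of weight $-1$, so $h_\Lambda=h'$.

Consequently, if $f_\Lambda=h_\Lambda+O(q^n)$ for every $\Lambda$, then applying this to $\Lambda'$ gives $f_\Lambda=h_\Lambda+O(q^{2n})$. Hence $f_\Lambda=h_\Lambda$.
\end{proof}

\section{Formal Hilbert modular forms}

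Let $S$ be the set of rational primes that split completely in $E$. Write $F_S$ and $V_S$ for the restricted products over $S$, and $\OO_S$ for the integers of $F_S$. The group $SL_2(F_S)$ acts on $\Sc(V_S)$ by the Weil representation of $Q_F$. This extends the Weil representation of $Q$, and
$$(\varphi|n(b))(x)=e(\tr bQ_F(x))\varphi(x),\qquad(\varphi|m(a))(x)=|a|^{-1}\varphi(x/a).$$
Fix an integer $M>0$. Let $\UU$ be the group of totally positive $t\in F$ which, at the places outside $S$, are units congruent to $1$ modulo $M$. Let $\kappa$ be a weight equal to $2$ at one real place of $F$ and to $1$ at the others, and put $k=d+1$.

\begin{prop}\label{hilbert}
Let $\mathbf f(\varphi)=\sum_{\alpha\gg0}\mathbf c(\alpha,\varphi)e(\tr\alpha z)$ be a formal series with coefficients in a finite-dimensional space, depending linearly on $\varphi\in\Sc(V_S)$. Assume:
\begin{itemize}
\item[(i)] $\mathbf c(\alpha,\varphi)$ depends only on the restriction of $\varphi$ to $Q_F=\alpha$, and is zero unless $M\alpha$ is integral outside $S$.
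\item[(ii)] $\mathbf f(\varphi|m(t))=\mathbf f(\varphi)|_\kappa m(t)$ for $t\in\UU$.
\item[(iii)] The restriction $\mathbf h(\varphi)$ of $\mathbf f(\varphi)$ to the diagonal is a cusp form of weight $k$. For $\gamma\in SL_2(\Z)$ one has $\mathbf h(\varphi)|\gamma=R(\gamma)\mathbf h(\varphi|\gamma)$, where the matrices $R(\gamma)$ lie in a finite set and do not depend on $\varphi$.
\end{itemize}
Then the components of $\mathbf f(\varphi)$ are Hilbert cusp forms of weight $\kappa$ on a subgroup of finite index in $SL_2(\OO_F)$.
\end{prop}

We need two lemmas.

\begin{lem}\label{dense}
$F_S^*/\UU\OO_S^*$ is finite and $\UU$ is dense in $\R_{>0}^d$. Given $\epsilon>0$, every point of $\R_{>0}^d$ of large enough norm is within a factor $1+\epsilon$, in each coordinate, of an element of $\UU\cap\OO_F$.
\end{lem}

\begin{proof}
The first group embeds in a ray class group. A Hecke character trivial on $F_S^*$ becomes trivial over the Galois closure of $E$, since there it is trivial at almost all primes of degree one. So it is trivial on $\R_{>0}^d$, and the density follows by duality.

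For the last assertion, fix an integer $n_0>1$ in $\UU$. Together with $\UU\cap\OO_F^*$ it generates a cocompact subgroup of $\R_{>0}^d$. Choose a finite subset of $\UU$ which is dense enough in a fundamental domain, and clear its denominators by an integer of $\UU$. Then multiply it by $\UU\cap\OO_F^*$ and by the positive powers of $n_0$.
\end{proof}

\begin{lem}\label{sturm}
There are constants $c$ and $M_0$, depending only on $k$, such that the Fourier coefficients of any cusp form $h$ of weight $k$ and any level satisfy
$$m^{-k/2}|a_m(h)|\le c\max_{\gamma\in SL_2(\Z)}\sum_{0<n\le M_0}n^{-k/2}|a_n(h|\gamma)| .$$
\end{lem}

\begin{proof}
Let $b=\max y^{k/2}|h|$. The left side is at most $e^{2\pi}b$. For a suitable $\gamma$, the maximum for $h|\gamma$ is attained at a point $\tau_0$ of height $y_0\ge1/2$.

Let $\chi$ be the continuous piecewise linear function which is $0$ up to $M_0-1$ and $1$ from $M_0$ on. The sum $\sum\chi(n)a_n(h|\gamma)e(n\tau_0)$ is the convolution of $h|\gamma$, at height $y_0/2$, with the inverse Fourier transform of $\chi(n)e^{-\pi ny_0}$. The $L^1$-norm of this kernel is bounded by a multiple of the Sobolev $H^1$-norm of $\chi(n)e^{-\pi ny_0}$. For large $M_0$ it is thus at most $2^{-k/2-1}$, uniformly in $y_0\geq 1/2$.

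So this sum contributes at most $b/2$ to $b$. In the remaining terms, which have $n\le M_0$, use $y_0^{k/2}e^{-2\pi ny_0}=O(n^{-k/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hilbert}]
We may assume $d>1$. We first prove convergence. Fix $\varphi$. Write $g\in SL_2(F_S)$ as $\gamma m(a)n(b)$ with $\gamma\in SL_2(\OO_S)$, and call $N(\alpha)|a|^2$ the \emph{size} of the pair $(\alpha,g)$. Put
$$C(\alpha,g)=\alpha^{-\kappa/2}\|\mathbf c(\alpha,\varphi|g)\| .$$
By (i), this does not depend on $b$. By (ii), both $C$ and the size are invariant under $(\alpha,g)\mapsto(t^2\alpha,gm(t))$ for $t\in\UU$.

Let $C^*(T)$ be the supremum of $C$ over pairs of size at most $T$. It is finite. Indeed, after moving by $\UU$ there are finitely many functions $\varphi|\gamma m(a)$. The relevant $\alpha$ then lie in a fixed lattice and have bounded norm, so they are finite in number modulo the units of $\OO_F$ in $\UU$ that fix these functions.

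Fix a real number $R_0>M_0$. Among positive vectors with a given trace, the norm has a strict maximum on the diagonal. As $M^{-1}\OO_F$ is discrete, there are $\vartheta<1$ and a small neighbourhood $\mathcal B$ of $(R_0,\dots,R_0)$ with the following property. If $\alpha_0\in\mathcal B$ and $\alpha\gg0$, then $N(\alpha)\le\vartheta N(\alpha_0)$ in each of the two cases
\begin{equation}\label{smaller}
\tr\alpha\le M_0;\qquad\qquad\tr\alpha=\tr\alpha_0\ \text{ and }\ 0\ne\alpha-\alpha_0\in M^{-1}\OO_F .
\end{equation}

Let $(\alpha_0,g)$ have large size $T$, with $C(\alpha_0,g)\ne0$. By Lemma \ref{dense} we may assume that $\alpha_0\in\mathcal B$ and $g=\gamma m(a)$ with $a^{-1}$ integral. With $m_0=\tr\alpha_0$ we have
\begin{equation}\label{isolate}
\int_{\OO_S}e(-\tr b\alpha_0)\,a_{m_0}\bigl(\mathbf h(\varphi|gn(b))\bigr)\,db
=\sum_{\substack{\tr\alpha=m_0\\\alpha-\alpha_0\in\OO_S}}\mathbf c(\alpha,\varphi|g).
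\end{equation}
On the right there are boundedly many terms besides $\alpha_0$. By (i) and \eqref{smaller}, they have size at most $\vartheta T$.

By (iii) and Lemma \ref{sturm}, the left side is at most a constant times
$$\max_{\gamma'\in SL_2(\OO_S)}\ \sum_{\tr\alpha\le M_0}C(\alpha,g\gamma').$$
The entries of $g\gamma'$ lie in $a\OO_S$, so the same holds for the element $a'$ in its decomposition. Hence each pair $(\alpha,g\gamma')$ in this sum has size at most $\vartheta T$. The $\alpha$ that contribute lie in $a^2$ times a fixed fractional ideal, so their number is $O(T^d)$.

Thus \eqref{isolate} gives $C^*(T)=O(T^d)\,C^*(\vartheta T)$, and so $C^*(T)\leq\exp(O(\log^2T))$. This growth is subexponential, so $\mathbf f(\varphi)$ converges on the product of upper half planes.

Now put $\mathbf u(\varphi)=\mathbf f(\varphi)|_\kappa J-R(J)\mathbf f(\varphi|J)$. It vanishes on the diagonal by (iii), and $\mathbf u(\varphi)|m(t)=\mathbf u(\varphi|m(t^{-1}))$ by (ii). So it vanishes at all points $it^2$ with $t\in\UU$. These are dense in $i\R_{>0}^d$, hence $\mathbf u=0$.

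It follows that $\mathbf f(\varphi)$ is fixed by $n(b)$ and $Jn(b)J^{-1}$ for all $b$ in some non-zero ideal. For $d>1$ these matrices generate a subgroup of finite index in $SL_2(\OO_F)$ \cite{Va}. Finally, a Hilbert modular form of non-parallel weight is cuspidal \cite[I.4]{Fr}.
\end{proof}

\section{The conjecture for surfaces with complex multiplication}

\begin{thm}\label{ladic}
Let $X$ be as in Theorem \ref{main} and let $\ell$ be a prime. Then
$$CH^2(X,1)\otimes\Q_\ell\stackrel{\partial}{\longrightarrow}\bigoplus_{u\nmid\ell}H_\ell^{G_u}$$
is surjective, where $u$ runs through all finite places of $K$ prime to $\ell$.
\end{thm}

\subsection{A linear form on the cokernel}

By taking norms we may assume $K\supset E$. By Remark \ref{dec} only $V$ matters, so we may replace an Abelian surface by its Kummer surface. Thus $X$ is a $K3$ surface. Fix an embedding $\Q_\ell\subset\C$, and suppose that the theorem fails.

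The groups $G_u$ act semisimply. So a non-zero linear form on the cokernel gives $\Q_\ell$-linear maps $\lambda_v:V_\ell\to\C$, not all zero, with $\lambda_{\sigma v}\circ\sigma=\lambda_v$ for $\sigma\in G_K$. We put $\lambda_v=0$ for $v\mid\ell$, and extend each $\lambda_v$ by zero on the N\'eron--Severi group. Let $dv$ be the measure which is the $G_K$-invariant probability measure above each place of $K$. Taking norms, we get
\begin{equation}\label{kills}
\int\lambda_v(\partial_v\xi)\,dv=0\qquad\text{for all }\xi\in CH^2(X_{\Qb},1).
\end{equation}
All our integrands are invariant under an open subgroup of $G_K$ and supported above finitely many places of $K$. So the integrals are finite sums with positive weights.

The field $E$ is spanned by isometries, so it acts by algebraic correspondences \cite{Bus,Huy}. It therefore acts on the families $(\lambda_v)$ satisfying \eqref{kills}. So we may assume that $\lambda_v(ax)=\iota(a)\lambda_v(x)$ for some embedding $\iota:E\to\C$. Let $\kappa$ be the weight with entry $2$ at $\iota|_F$.

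By Lemma \ref{nearby} there are a place $v_0$, over a non-split prime $\p$ of $F$, and $x_0\in N_{v_0}$ with $\lambda_{v_0}(x_0)\ne0$. Put $\alpha_0=Q_F(x_0)$ and take $\Omega$ as in Lemma \ref{separate}.

We now choose $L$. View $x_0^\p$ in $V(\A_f)$, with $\p$-component zero. Take an even lattice $L_V\subset V$ so small that $x_0^\p$ lies in the dual of $\hat L_V$ and $x_0^\p+\hat L_V\subset V_\p\oplus\Omega$. By the theorems of Nikulin and Witt, there is an even unimodular $L\subset\V$ with $L\cap V=L_V$. Since $L$ projects onto the dual of $L_V$, there is $w_0\in W$ such that, for $x\in V(\A_f)$,
\begin{equation}\label{glue}
x+w_0\in\hat L\iff x\in x_0^\p+\hat L_V .
\end{equation}

\subsection{Specializing the cycles}

Suppose $N_v\ne0$, so that $p\notin S$. For $x\in N_v\oplus W$, put $\nu_v^S(x)=\nu_v(x)$ if $x$ lies in $L$ at all primes outside $S\cup\{p\}$, and $\nu_v^S(x)=0$ otherwise.

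Let $\phi$ be a special function whose restriction to $Q=m$ has the form $\varphi_m\otimes1_{\hat L^S}$, with $\varphi_m\in\Sc(\V_S)$. Define
$$Z_v(\phi)=\sum_{0\ne x\in N_v}\ \sum_{w\in W}\varphi_{Q(x+w)}(x+w)\,\nu_v^S(x+w)\,x .$$

\begin{prop}\label{special}
If $\phi$ is principal, there is $\xi\in CH^2(X_{\Qb},1)\otimes\C$ such that the $V$-component of $\partial_v\xi$ is $Z_v(\phi)$ for every $v\nmid\ell$.
\end{prop}

\begin{proof}
By Witt's theorem, the inclusion of $V$ in $H^2(X(\C),\Q(1))$ extends to $\V$. After applying a rational isometry of the N\'eron--Severi space, we may assume that $\V^\perp$ contains an ample class. So $X$ is the fibre of one of our families at a point $y$. By Lemma \ref{functorial}(a), this family carries a cycle with residue divisor $Z(\phi)$. Let $\xi$ be its specialization at $y$. Let $c$ be the $\V$-component of its $\ell$-adic class, over a large number field.

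Congruence groups $\Gamma\subset SO(10,2)$ have $H^0(\Gamma,\V)=H^1(\Gamma,\V)=0$ \cite[Chapter IX]{Ma}. So $c$ is determined by its residues. It therefore descends to a component $Y$ of a GSpin Shimura variety whose level is neat and equal to $GSpin(\hat L)$ outside $S$.

If $N_v=0$, both sides vanish by Lemma \ref{nearby}(a). Otherwise $p\notin S$, and $Y$ has a smooth model at $v$ to which the local system extends \cite{Kis,KMP}. At every level prime to $p$, the geometric components of the generic and special fibres correspond \cite[Corollary 4.1.11]{MP2}. So the two fibres have the same geometric monodromy, and no open subgroup of it fixes a non-zero vector. It follows that $c$ has no residue along the special fibre, and that no special divisor contains the special fibre.

Let $\mathcal R$ be the completed strict local ring of the model at the reduction of $y$. A non-zero $p$-integral special endomorphism $x$ deforms exactly over a principal divisor $g_x=0$ of $\mathcal R$. These divisors are the branches of the special divisors \cite[\S\S4.3, 4.5]{AGHM}.

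The local system is constant over $\mathcal R$, which is factorial with $\ell$-divisible unit group. By Kummer theory, a class in $H^1$ of the complement of a divisor in $\operatorname{Spec}\mathcal R$ is determined by its residues. Hence over $\mathcal R$
$$c=\sum_x\phi(x)\,x\otimes(g_x),$$
where $(g_x)$ is the Kummer class and $\phi$ is evaluated away from $p$. The terms with $x\in W$ have no $V$-component. For the others, $g_x(y)\ne0$ and $\ord_vg_x(y)=\nu_v(x)$. The result now follows from Section \ref{boundary}.
\end{proof}

\subsection{The Hilbert modular form}

Let $W_0$ be the lattice $W\cap L$ with the primes of $S$ inverted. By Lemma \ref{mult}, $\nu_v^S(x+w)$ is zero unless $w$ lies in the dual $W_0^\vee$. It depends only on the class $\mu$ of $w$ in the finite group $W_0^\vee/W_0$. For $\varphi\in\Sc(V_S)$ and $\alpha\gg0$, put
$$c_\mu(\alpha,\varphi)=\int\sum_{\substack{x\in N_v\\Q_F(x)=\alpha}}\varphi(x)\,\nu_v^S(x+\mu)\,\lambda_v(x)\,dv,\qquad
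f_\mu(\varphi)=\sum_\alpha c_\mu(\alpha,\varphi)e(\tr\alpha z).$$
For a given $\alpha$, only the places $v$ over one prime of $F$ contribute, by Lemma \ref{nearby}(b).

\begin{lem}\label{cusp}
Each $f_\mu(\varphi)$ is a Hilbert cusp form of weight $\kappa$.
\end{lem}

\begin{proof}
We check the hypotheses of Proposition \ref{hilbert} for $\mathbf f=(f_\mu)$. Take $M$ from Lemma \ref{mult}(c). If $\nu_v^S(x+\mu)>0$, then $[ax,a'x]=\tr_{E/\Q}(a\bar a'Q_F(x))$ is integral outside $S$ for all $a,a'\in M\OO_E$. This gives (i), after enlarging $M$. The same lemma shows that $\nu_v^S(tx+\mu)=\nu_v^S(x+\mu)$ for $t\in\UU$. As $\lambda_v(tx)=\iota(t)\lambda_v(x)$, we get (ii).

For $\phi$ as in the previous subsection, put $\Lambda(\phi)=\int\lambda_v(Z_v(\phi))\,dv$. This is a finite sum by (i). By \eqref{kills} and Proposition \ref{special}, it vanishes when $\phi$ is principal. So $\Lambda$ extends to a linear form on all special functions which kills the principal ones.

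Let $h_\mu$ be the diagonal restriction of $f_\mu$. For $\psi\in\Sc(W_S)$, let $\theta_\mu(\psi)=\sum_{w\in\mu}\psi(w)q^{Q(w)}$. Then
\begin{equation}\label{product}
f_\Lambda(\varphi\otimes\psi\otimes1_{\hat L^S})=\sum_\mu\theta_\mu(\psi)\,h_\mu(\varphi).
\end{equation}
By Proposition \ref{modular}, this is a cusp form of weight $7$, equivariant in $\varphi\otimes\psi$.

At any point $\tau$, the vectors $(\theta_\mu(\psi)(\tau))_\mu$ span the whole space. To see this, let $\psi$ be the characteristic function of smaller and smaller neighbourhoods of one vector of $W_0^\vee$. So near each $\tau$ we can solve \eqref{product} for the $h_\mu(\varphi)$ by Cramer's rule. Hence they converge and are holomorphic.

The $\theta_\mu$ have weight $6-d$, and they transform under $SL_2(\Z)$ through the Weil representations on $\psi$ and on the finite set of $\mu$. So \eqref{product} gives (iii), in weight $7-(6-d)=d+1$.
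\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{ladic}]
Let $\varphi$ be the characteristic function of the $S$-part of $x_0^\p+\hat L_V$, and let $f=f_{w_0}(\varphi)$. By \eqref{glue}, its coefficients are
$$c(\alpha)=\int\sum_{\substack{x\in N_v\\Q_F(x)=\alpha}}1_{\hat L^p}(x+w_0)\,\nu_v(x+w_0)\,\lambda_v(x)\,dv .$$
Let $\varpi\in\OO_F$ generate a positive power of $\p$, and put
$$b_n=\iota(\varpi)^{-n}c(\varpi^{2n}\alpha_0).$$
We show that the sequence $b_n$ is both bounded and unbounded.

Let $\Theta$ be the space of theta series
$$\sum_{x\in N_{v_0}}\Phi(x)\lambda_{v_0}(x)e(\tr Q_F(x)z),\qquad\Phi\in\Sc(N_{v_0}\otimes\A_f).$$
It consists of cusp forms of weight $\kappa$ and is stable under $SL_2(F)$. By Lemma \ref{cusp} we can write $f=f'+f''$, where $f'\in\Theta$ and $f''$ is orthogonal to $\Theta$ for the Petersson product.

Let $C$ be the coset $\varpi^{2n}\alpha_0(\OO_\p^*)^2$ in $F_\p^*$. For a form $g$, let $g_C$ be the part of its Fourier expansion with $\alpha\in C$. On forms of a given level, $g\mapsto g_C$ is a finite linear combination of translations by elements of $F$. So it preserves both $\Theta$ and $\Theta^\perp$.

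By Lemma \ref{nearby}, only places $v$ over $\p$ contribute to $f_C$. For these $N_v\simeq N_{v_0}$, and $\lambda_v$ corresponds to a multiple of $\lambda_{v_0}$. By Lemma \ref{mult}, $\nu_v(x+w_0)1_C(Q_F(x))$ is a Schwartz function on $N_v\otimes\Q_p$. Hence $f_C\in\Theta$, and so $f''_C\in\Theta\cap\Theta^\perp=0$.

Thus $c(\varpi^{2n}\alpha_0)$ is the corresponding coefficient of $f'$, for every $n$. If $f'$ is given by $\Phi$, then
$$b_n=\sum_{Q_F(x)=\alpha_0}\Phi(\varpi^nx)\lambda_{v_0}(x).$$
Since $\p$ does not split, the equation $Q_F(x)=\alpha_0$ bounds $x$ at $\p$. At the other finite places $\varpi$ is a unit. So the $x$ that contribute lie in a finite set independent of $n$, and $b_n$ is bounded.

On the other hand,
$$b_n=\int\sum_{\substack{x\in N_v\\Q_F(x)=\alpha_0}}1_{\hat L^p}(\varpi^nx+w_0)\,\nu_v(\varpi^nx+w_0)\,\lambda_v(x)\,dv .$$
For the same reason, this is a sum over a fixed finite set of pairs $(v,x)$, with fixed positive weights. Let $n$ run through the factorials. Then $\varpi^n$ tends to $0$ at $\p$ and to $1$ at the other finite places, so $\varpi^nx\to x^\p$. By Lemma \ref{mult} there are two cases.
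\begin{itemize}
\item If $x^\p+w_0\notin\hat L$, the coefficient of $\lambda_v(x)$ stays bounded.
\item If $x^\p+w_0\in\hat L$, this coefficient tends to $+\infty$. In this case $x^\p\in\Omega$ by \eqref{glue}, so $\lambda_v(x)=\lambda_{v_0}(x_0)$ by Lemma \ref{separate}.
\end{itemize}
The second case occurs for $(v_0,x_0)$, and $\lambda_{v_0}(x_0)\ne0$. So $b_n$ is unbounded, which is a contradiction.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{main}]
Choose $\ell\in S$. For $u\in U$ prime to $\ell$, the space $\Pic(\XX_u)\otimes\Q_\ell$ injects into $H_\ell^{G_u}$. So Theorem \ref{ladic} gives surjectivity onto the sum over these $u$. For $u\mid\ell$, apply Lemma \ref{nearby}(a) with a different prime in place of $\ell$. It shows that $\Pic(\XX_u)\otimes\Q$ comes from $NS(X_{\Qb})$. By Remark \ref{dec}, the boundary at such $u$ can be adjusted without changing it elsewhere.
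\end{proof}

\section{Some applications}

In this section $X$ is as in Theorem \ref{main}.

\subsection{Torsion in codimension two}

\begin{cor}
For every $n\ge1$, the $n$-torsion subgroup of $CH^2(X)$ is finite.
\end{cor}

\begin{proof}
Let $\ell$ be a prime, and shrink $U$ so that $\ell$ is invertible on it. The $\ell$-torsion of $CH^2(\XX)$ is then finite \cite[\S1]{CTR}, so its $\ell$-primary torsion is of cofinite type. As $\Sigma_X$ is torsion, this group maps onto the $\ell$-primary torsion of $CH^2(X)$, which is therefore of cofinite type too.
\end{proof}

\subsection{Other degrees}

\begin{cor}
If $X$ is Abelian, then for all $m,n\geq1$ the map
$$CH^m(X,n)\otimes\Q\longrightarrow\bigoplus_{u\in U}CH^{m-1}(\XX_u,n-1)\otimes\Q$$
is surjective.
\end{cor}

\begin{proof}
For $n>1$ the target is zero, since Parshin's conjecture holds for Abelian surfaces over finite fields \cite{Ka}. For $n=1$ and $m\ne2$, each summand is zero or is spanned by a cycle coming from $X$, and decomposable elements suffice. The remaining case is Conjecture \ref{conj}.
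\end{proof}

\subsection{Selmer groups}

\begin{cor}
If $X$ is Abelian, then $H^1_f(K,H_\ell)=0$ for every prime $\ell$.
\end{cor}

\begin{proof}
We may assume $K\supset E$. For the N\'eron--Severi summand, the claim follows from finiteness of class groups. So let $c$ be a cocycle representing a class in $H^1_f(K,V_\ell)$.

The surface $X$ has potentially good reduction everywhere. So at every place the boundary is defined in the rational N\'eron--Severi group of the geometric reduction. The argument at the end of Section 7 shows that these boundaries can be prescribed freely among the $G_u$-invariant classes.

Fix $u\nmid\ell$. By Tate's theorem on divisors, cycles with no boundary away from $u$ have boundaries spanning $H_\ell^{G_u}$. At the other places such a cycle extends to a smooth model over a finite extension, so its class lies in $H^1_f$ (above $\ell$, by \cite{Niz}). Global reciprocity and local duality now show that $c$ is a coboundary on $G_u$.

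Put $H=\Ker r$. It lies in $G_K$, is normal in $G_F$, and acts trivially on $V_\ell$. If $g\in G_F\setminus G_E$ lies in a decomposition group away from $\ell$, then $g^2\in H$ and $c(g^2)=0$. By Chebotarev's theorem, this holds for all $g\in G_F\setminus G_E$. Applying it to $gh$ with $h\in H$ gives $c(ghg^{-1})=-c(h)$.

Every element of $G_K$ is a product of two such $g$. So $c(h)$ is fixed by $G_K$, and is therefore zero. Thus $c$ factors through the Abelian group $G_K/H$. By Lemma \ref{nearby}(a), this group contains an element with no non-zero fixed vector in $V_\ell$. Hence $c$ is a coboundary.
\end{proof}

\end{document}
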